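# A negative solution of the Carleson–Garnett problem on harmonic interpolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the disc, a sequence is interpolating for bounded harmonic functions if and only if it is separated and satisfies the Carleson condition. We show that this fails in $\mathbb R^{n+1}$ for every $n\ge2$, answering a question left open by Carleson and Garnett in 1975. Our example can be arbitrarily widely separated and satisfies the Carleson condition with an exponent smaller than $n$. It is nevertheless a set of uniqueness for bounded harmonic functions. In the positive direction, every separated Carleson sequence in the half-space becomes interpolating after a vertical compression. Hence interpolating sequences have no bi-Lipschitz invariant description.

## 1. Introduction

Let $\Omega$ be the unit ball $\mathbb B\subset\mathbb R^{n+1}$ or the half-space $\mathbb H=\mathbb R^n\times(0,\infty)$. Write $y_z=\operatorname{dist}(z,\partial\Omega)$, and let $\beta$ be the hyperbolic distance. A countable set $Z\subset\Omega$ is *interpolating* if every bounded real function on $Z$ is the restriction of a bounded harmonic function. It is *$R$-separated* if $\beta(z,z')\ge R$ for distinct $z,z'\in Z$, and *separated* if this holds for some $R>0$. Put
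$$\|Z\|_\alpha=\sup_{a\in\partial\Omega,\ \rho>0}\ \rho^{-\alpha}\sum_{z\in Z,\ |z-a|<\rho}y_z^\alpha .$$
We call $Z$ *Carleson* if $\|Z\|_n<\infty$. Note that $\|Z\|_n\le\|Z\|_\alpha$ for $\alpha\le n$.

### Known results

For $n=1$, Garnett [G1] proved that $Z$ is interpolating if and only if it is separated and Carleson. These are Carleson's conditions [C] for bounded analytic functions. In higher dimensions the best general result is, to our knowledge, the following.

**Theorem (Carleson–Garnett [CG]).** *An interpolating sequence in $\mathbb H$ is separated and Carleson. Conversely, a separated Carleson sequence is a finite union of sets $Z_i$ such that each $Z_i\cup Z_j$ is interpolating.*

Whether a separated Carleson sequence must itself be interpolating when $n\ge2$ was left open; see [BN, §6]. Versions for $L^q$ and BMO were studied by Amar [A] and Garnett [G2].

Blasi and Nicolau [BN] considered the cone $h^+$ of positive harmonic functions. They call $Z$ *interpolating for $h^+$* if, for some $\varepsilon>0$, all positive data with $|\log v_z-\log v_{z'}|\le\varepsilon\beta(z,z')$ are interpolated by a function in $h^+$. For $n=1$ they proved that a separated $Z$ has this property if and only if, for some $C$ and some $\alpha<n$,
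$$\#\{z\in Z:\beta(z,w)\le l\}\le Ce^{\alpha l}\qquad(w\in Z,\ l>0).\tag{1}$$
They also left the case $n\ge2$ open.

### New results

Let $\mathcal H=h^+-h^+$. This space contains the Poisson integrals of finite measures, of $L^q$ functions ($1\le q\le\infty$), and of BMO functions.

**Theorem A.** *Let $n\ge2$, and let $\Omega=\mathbb B$ or $\mathbb H$. There is $K=K(n)$ such that for every $R>0$ there are $\alpha<n$ and an $R$-separated set $Z\subset\Omega$ with $\|Z\|_n\le\|Z\|_\alpha\le K$ and the following property.*

*For every $\zeta\in\Omega$ and every finite $F\subset Z$ there is $\lambda\in\ell^1(Z\setminus F)$ such that*
$$u(\zeta)=\sum_{z\in Z\setminus F}\lambda_z\,u(z)\qquad\text{for all }u\in\mathcal H,\tag{2}$$
*with absolute convergence. Moreover, there is $\tau>0$ such that this property persists if each point of $Z$ is moved a hyperbolic distance at most $\tau$.*

For $Z\subset\mathbb H$ put $Z^\varepsilon=\{(x,\varepsilon y):(x,y)\in Z\}$. The next theorem says what the two classical conditions do characterize.

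**Theorem B.** *Let $n\ge1$, and let $Z\subset\mathbb H$ be $R$-separated with $\|Z\|_n\le K$. Then $Z^\varepsilon$ is interpolating for $0<\varepsilon\le\varepsilon_0(n,R,K)$, with an interpolation constant depending only on $R$. Conversely, if some $Z^\varepsilon$ is interpolating, then $Z$ is separated and Carleson.*

**Corollary C.** *Let $n\ge2$.*

1. *There is a separated Carleson sequence such that every $u\in\mathcal H$ vanishing at all but finitely many of its points vanishes identically. In particular, it is not interpolating.*
2. *There is a separated sequence that satisfies (1) with $\alpha<n$ and is not interpolating for $h^+$.*
3. *There are two interpolating sequences in $\mathbb H$ whose union is separated but not interpolating.*
4. *For every $\varepsilon>0$ there is an interpolating sequence in $\mathbb H$ whose image under $(x,y)\mapsto(x,(1+\varepsilon)y)$ is not interpolating. Thus no condition invariant under bi-Lipschitz self-maps of $\mathbb H$, Euclidean or hyperbolic, characterizes interpolating sequences.*

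### Method and credit

Theorem B draws on the Key Lemma of Garnett, Mourgoglou and Tolsa [GMT, Lemma 3.7]; see also [G3]. They place a pole at height $\varepsilon\ell(Q)$ above each stopping cube $Q$. The harmonic measures of these low poles concentrate on disjoint sets, so local boundary data can be glued into one bounded harmonic function. From this they deduce a packing condition. (Disjoint sets of this kind go back to [CG].) Theorem B runs their argument in the opposite direction, from packing to gluing.

For Theorem A we again place one low pole above each cell, but its relative height now varies with the cell. We remove a given boundary function by subtracting Poisson kernels, one generation at a time. The $p$-th power of the remainder, for a small $p$, loses a fixed fraction of its integral at each step, however low the poles are. This phenomenon is due to Wolff [W], and the inequality behind it to Aleksandrov and Kargaev [AK]. Bourgain and Wolff [BW] used it to make Cauchy data vanish on a set of positive measure.

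Here the remainder must tend to zero on the *whole* boundary, with a packing bound at *every* location and scale. We achieve both by tying the geometry to a majorant $s$ of the remainder. The relative height of a pole is proportional to $s^{p/n}$, and the size of its cell is proportional to $1/s$.

Throughout, $N=n+1$. The constants $C,c,c_0$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $n$.

## 2. Two lemmas

In both models the formula for $\cosh\beta$ gives
$$e^{\beta(z,w)}\asymp\frac{(|z-w|+y_z+y_w)^2}{y_zy_w}.\tag{3}$$

**Lemma 1.** *For $1\le\alpha\le n$ we have $\|Z\|_\alpha\asymp\sup_{w\in\Omega}\sum_{z\in Z}e^{-\alpha\beta(z,w)}$.*

*Proof.* Given $a$ and $\rho$ (in the ball we may assume $\rho\le2$), take $w$ on the inner normal at $a$ with $y_w=\rho/2$. By (3), $e^{-\beta(z,w)}\ge cy_z/\rho$ when $|z-a|<\rho$. This gives one inequality.

Given $w$, let $a$ be a nearest boundary point. For $z\in Z$ let $j\ge0$ be least with $|z-a|<2^jy_w$. Then $e^{-\beta(z,w)}\le C4^{-j}y_z/y_w$. So the points with a given $j$ contribute at most $C2^{-j\alpha}\|Z\|_\alpha$. ∎

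Put $\varphi_h(v)=(v^2+h^2)^{-N/2}$. For small $h$ the next lemma is the Aleksandrov–Kargaev inequality [AK, BW]. We need it for all $h\in[0,1]$.

**Lemma 2.** *Let $n\ge2$. There are $p\in(0,\frac13]$, $\kappa>0$ and $D\ge1$, depending only on $n$, such that*
$$\int_{\{w\in\mathbb R^n:\,|w|<D\}}\big(|1-\varphi_h(|w|)|^p-1\big)\,dw\le-\kappa\qquad(0\le h\le1).$$

*Proof.* We have $\int_0^\infty\log|1-v^{-2}|\,dv=0$, because the primitive
$$(v-1)\log|v-1|+(v+1)\log(v+1)-2v\log v$$
tends to $0$ at both ends. Substituting $v=\rho^{N/2}$ gives $\int_0^\infty\log|1-\rho^{-N}|\,\rho^{(n-1)/2}d\rho=0$. The logarithm is positive for $\rho<\rho_0:=2^{-1/N}$ and negative for $\rho>\rho_0$. Since $n>1$,
$$\int_0^\infty\log|1-\rho^{-N}|\,\rho^{n-1}d\rho=\int_0^\infty\log|1-\rho^{-N}|\,\rho^{\frac{n-1}2}\Big(\rho^{\frac{n-1}2}-\rho_0^{\frac{n-1}2}\Big)d\rho<0 .$$

Let $\Phi_p(\rho)=|1-\rho^{-N}|^p-1$. As $p\downarrow0$, $\Phi_p/p$ decreases to $\log|1-\rho^{-N}|$, and $\Phi_{1/3}(\rho)\rho^{n-1}$ is integrable. So we can fix $p\le\frac13$ with $\int_0^\infty\Phi_p\,\rho^{n-1}d\rho<0$.

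Let $I(h)$ be the integral in the statement, taken over all of $\mathbb R^n$. With $\rho^2=|w|^2+h^2$,
$$I(h)=|S^{n-1}|\int_0^\infty\Phi_p(\rho)V_h(\rho)\rho^{n-1}d\rho,\qquad V_h(\rho)=\mathbf 1_{\{\rho>h\}}\,(1-h^2/\rho^2)^{\frac{n-2}2}.$$
The function $V_h$ is nondecreasing, so $\Phi_p(\rho)\,(V_h(\rho)-V_h(\rho_0))\le0$. Hence $I(h)\le V_h(\rho_0)I(0)<0$ if $h<\rho_0$. If $h\ge\rho_0$, then $I(h)<0$ because $\Phi_p<0$ on $(h,\infty)$.

Finally, for every $h$,
$$\big||1-\varphi_h(|w|)|^p-1\big|\le\min(|w|^{-pN},|w|^{-N}),$$
and the right side is integrable. Thus $I$ is continuous, $\max_{[0,1]}I<0$, and the integrals over $|w|\ge D$ tend to $0$ uniformly in $h$ as $D\to\infty$. ∎

## 3. The construction

In Sections 3–5 we take $n\ge2$ and work in $\mathbb B$. Let $S=\partial\mathbb B$, with surface measure and Euclidean distance, and let $\Delta(x,\rho)=\{t\in S:|t-x|<\rho\}$. Gradients are tangential. A Lipschitz function with $|\nabla g|\le A$ a.e. on $S$, or on a cap smaller than a hemisphere, is $2A$-Lipschitz there.

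There are two free parameters. First we choose $r>0$ small in terms of $n$ and $R$, and put
$$\eta=\tfrac18(r/4)^N,\qquad\theta=1-\eta .$$
Then we choose $\mu\in(0,\eta]$ small in terms of $n$ and $r$, and put $\delta_k=\mu^{2k+1}$. Only finitely many smallness conditions occur, and none depends on $k$.

We construct functions $s_k$ on $S$, starting from $s_0=1$, such that
$$0<s_k\le1,\qquad \ell_k:=\delta_k/s_k\ \text{ is $\mu$-Lipschitz},\qquad\ell_k\le\mu.\tag{4}$$

Suppose $s_k$ is given. We drop the index $k$ and write $s_+,\ell_+$ for $s_{k+1},\ell_{k+1}$.

Let $X=X_k\subset S$ be a maximal set for which the caps $\Delta(x,\ell(x))$ are pairwise disjoint. It is finite. By maximality, for each $t\in S$ there is $x\in X$ with
$$|t-x|<\ell(t)+\ell(x)\le2\ell(x)+\mu|t-x|.$$
So $S$ has a Borel partition into *cells* $Q_x$, $x\in X$, with
$$\Delta(x,\ell(x))\subset Q_x\subset\Delta(x,3\ell(x)).$$

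Above each cell we place a pole $z_x$:
$$h_x=s(x)^{p/n},\qquad y_x=r\ell(x)h_x,\qquad z_x=(1-y_x)x,\qquad\psi_x(t)=\Big(\frac{r\ell(x)}{|t-z_x|}\Big)^N .$$
The function $\psi_x$ is a positive multiple of the Poisson kernel with pole $z_x$. Define
$$\Psi=\sum_{x\in X}s(x)\psi_x,\qquad G=s+\Psi,\qquad s_+=\frac{|s-\Psi|+\eta G}{\theta}.\tag{5}$$
Note that $\eta G\le s_+\le2G$. The cells and poles just defined are said to have *generation $k$*. **The set $Z$ consists of the poles of all generations.**

We record some elementary facts. Since $|t-z_x|^2=y_x^2+(1-y_x)|t-x|^2$ and $y_x\le\mu$, for all $t\in S$,
$$|t-z_x|\ge\max\big(y_x,\tfrac12|t-x|\big),\qquad\psi_x(t)=(1+O(\mu))\,\varphi_{h_x}\Big(\frac{|t-x|}{r\ell(x)}\Big).\tag{6}$$
If $t\in Q_x$ and $x'\in X\setminus\{x\}$, then (4) and the disjointness of the cells give
$$\frac{s(x)}{s(t)}=\frac{\ell(t)}{\ell(x)}\in[1-3\mu,1+3\mu],\qquad|t-x'|\ge\ell(x'),\qquad|t-x'|\ge\tfrac12\ell(t).\tag{7}$$

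**Lemma 3.** *Let $t\in Q_x$.*

(a) *For every $\rho>0$,*
$$\sum_{x'\ne x,\ |x'-t|\ge\rho}s(x')\psi_{x'}(t)\le\frac{Cr^N\delta}{\rho}.$$
*In particular, $0\le\Psi(t)-s(x)\psi_x(t)\le Cr^Ns(t)$.*

(b) $4\eta\,s(t)\le\Psi(t)\le\frac54\sqrt{s(t)}$.

(c) *$|t-z_{x'}|^{-1}\le4G(t)/(r\delta)$ for every $x'\in X$.*

*Proof.* (a) Let $x'\ne x$. For $v\in\Delta(x',\ell(x')/2)$, (7) gives $\frac12|t-x'|\le|t-v|\le2|t-x'|$. Using $s\ell=\delta$ and (6),
$$s(x')\psi_{x'}(t)\le Cr^N\delta\,\frac{\ell(x')^n}{|t-x'|^N}\le Cr^N\delta\int_{\Delta(x',\ell(x')/2)}\frac{dv}{|t-v|^N}.$$
These caps are disjoint, and $\int_{|v-t|\ge\rho/2}|t-v|^{-N}dv\le C/\rho$. For the last assertion take $\rho=\ell(t)/2$.

(b) We have $|t-z_x|\le4\ell(x)$, so $\psi_x(t)\ge8\eta$. Also $s(x)\ge s(t)/2$. This proves the lower bound. Since $pN/n\le\frac12$,
$$s(x)\psi_x(t)\le s(x)h_x^{-N}=s(x)^{1-pN/n}\le\sqrt{s(x)}.$$
By (a) and (7), $\Psi(t)\le(1+Cr^N)\sqrt{s(t)}$.

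(c) If $x'\ne x$, then $|t-z_{x'}|^{-1}\le4/\ell(t)=4s(t)/\delta$ by (6) and (7). For $x'=x$,
$$\frac1{|t-z_x|}=\frac{\psi_x(t)^{1/N}}{r\ell(x)}\le\frac{s(x)(1+\psi_x(t))}{r\delta}\le\frac{2G(t)}{r\delta}.\qquad∎$$

**Lemma 4.** *Condition (4) holds for $k+1$. Moreover,*
$$s_+\le5\sqrt s,\qquad\ell_+\le\mu\ell,\qquad\ell_+(t)\le|t-z_x|\quad(t\in S,\ x\in X).\tag{8}$$

*Proof.* By Lemma 3(b),
$$s-\Psi\le1-4\eta,\qquad \Psi-s\le\tfrac54\sqrt s-s\le\tfrac{25}{64},\qquad G\le\tfrac94\sqrt s .$$
Hence $s_+\le(1-4\eta+3\eta)/\theta=1$, and $s_+\le2G\le5\sqrt s$.

Next, $\ell_+=\mu^2\delta/s_+\le\mu^2\delta/(\eta G)$. Since $G\ge s$ and $\mu\le\eta$, this is at most $\mu\ell$. By Lemma 3(c) it is also at most $4\mu^2(r\eta)^{-1}|t-z_x|\le|t-z_x|$.

Finally, $|\nabla s|\le\mu s^2/\delta$ a.e., and $|\nabla\psi_x|\le N\psi_x/|t-z_x|$. So Lemma 3(c) gives
$$|\nabla s_+|\le\frac{CG^2}{r\delta}\le\frac{Cs_+^2}{r\eta^2\delta}\quad\text{a.e.}$$
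Therefore $|\nabla\ell_+|=\mu^2\delta|\nabla s_+|/s_+^2\le C\mu^2/(r\eta^2)\le\mu/2$ a.e., and $\ell_+$ is $\mu$-Lipschitz. ∎

This completes the inductive construction.

**Lemma 5.** *There is $c_0>0$ such that, with $\gamma=1-c_0r^n$,*
$$\int_{Q_x}s_+^p\le\gamma\int_{Q_x}s^p\qquad(x\in X).$$

*Proof.* Write $\varphi(t)=\varphi_{h_x}(|t-x|/(r\ell(x)))$, and recall that $\mu\le\eta\le r^N$. By (6), (7) and Lemma 3(a), on $Q_x$ we have
$$s/s(x)=1+O(r^N),\qquad\Psi/s(x)=\varphi+O\big(r^N(1+\varphi)\big).$$
Hence
$$s_+/s(x)\le|1-\varphi|+Cr^N(1+\varphi)\quad\text{on }Q_x .$$

Let $\Delta'=\Delta(x,Dr\ell(x))$, which lies in $Q_x$ since $r$ is small. On $Q_x\setminus\Delta'$ we have $\varphi\le1$, so $(s_+/s(x))^p-1\le Cr^N$. On $\Delta'$, subadditivity of the $p$-th power gives
$$(s_+/s(x))^p-1\le\big(|1-\varphi|^p-1\big)+Cr^{Np}(1+\varphi^p).$$

We integrate using the identity
$$\int_Sg(|t-x|)\,dt=\int_{\{w\in\mathbb R^n:\,|w|<2\}}g(|w|)\,(1-|w|^2/4)^{\frac{n-2}2}dw .$$
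On $\Delta'$ the last factor is $1+O(\mu)$. Also $\int_{|w|<D}\varphi_h(|w|)^p\,dw\le C$ uniformly in $h$. After rescaling, Lemma 2 yields
$$\int_{Q_x}\big((s_+/s(x))^p-1\big)\le(r\ell(x))^n(-\kappa+Cr^{Np})+Cr^N|Q_x|\le-cr^n|Q_x|,$$
because $|Q_x|\asymp\ell(x)^n$, $N>n$, and $r$ is small. Since $s(x)^p|Q_x|\le(1+3\mu)\int_{Q_x}s^p$, the lemma follows. ∎

## 4. Separation and packing

**Lemma 6.** *If $r$ is small enough, $Z$ is $R$-separated.*

*Proof.* Let $z,z'$ be the poles above $x\in X_k$ and $x'\in X_m$, with heights $y,y'$.

If $k=m$ and $x\ne x'$, then $\max(y,y')\le r|x-x'|\le r(|z-z'|+y+y')$.

If $k<m$, then (8) gives
$$y'\le r\ell_m(x')\le r\ell_{k+1}(x')\le r|x'-z|\le r(|z-z'|+y').$$

In both cases (3) gives $e^{\beta(z,z')}\ge c/r$. ∎

Now choose $\sigma\in(0,p/2]$ so small that
$$(r\mu^2)^{-\sigma}\le2,\qquad\gamma\mu^{-2\sigma}\le1-\tfrac12c_0r^n,\tag{9}$$
and put $\alpha=n-\sigma$.

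**Lemma 7.** *We have $\|Z\|_\alpha\le C$, with $C$ depending only on $n$.*

*Proof.* Fix $a\in S$ and $0<\rho\le2$. Let $k\ge0$ be least with $\ell_k(a)\le3\rho$. A pole with $|z_x-a|<\rho$ has $y_x<\rho$ and $|x-a|<2\rho$.

*Generations before $k$.* Suppose such a pole has generation $j<k$. By (8), $\ell_{j+1}(a)<\rho$, so $j=k-1$. Then $\ell_{k-1}(x)>3\rho-2\mu\rho>2\rho$, so $a\in\Delta(x,\ell_{k-1}(x))$. These caps are disjoint. Thus there is at most one such pole, and it contributes at most $\rho^\alpha$.

*A bound for $s_k$.* Let $\Delta^*=\Delta(a,100\rho)$ and $\delta_{-1}=\mu^{-1}$. We claim that
$$s_k^p\le5(\delta_{k-1}/\rho)^\sigma\quad\text{on }\Delta^*.\tag{10}$$
This is trivial for $k=0$. For $k\ge1$ we have $\ell_{k-1}\ge3\rho-100\mu\rho\ge\rho$ on $\Delta^*$, that is, $s_{k-1}\le\delta_{k-1}/\rho$. By (8), $s_k^p\le5s_{k-1}^{p/2}\le5s_{k-1}^\sigma$, which proves (10).

*Generations $m\ge k$.* On $\Delta^*$ we have $\ell_k\le4\rho$, and hence $\ell_j\le4\mu^{j-k}\rho$ for $j\ge k$. So a cell of generation $j\ge k$ that meets $\Delta^*$ has diameter at most $28\mu^{j-k}\rho$.

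Fix $m\ge k$. Let $E_m$ be the union of the cells of generation $m$ that meet $\Delta(a,2\rho)$. For $j=m-1,\dots,k$, let $E_j$ be the union of the cells of generation $j$ that meet $E_{j+1}$. Summing the diameter bounds shows, by downward induction, that every $E_j$ lies in $\Delta^*$. By Lemma 5,
$$\int_{E_{j+1}}s_{j+1}^p\le\int_{E_j}s_{j+1}^p\le\gamma\int_{E_j}s_j^p .$$
Together with (10), this gives
$$\int_{E_m}s_m^p\le C\gamma^{m-k}\rho^{n-\sigma}\delta_{k-1}^\sigma .$$

For $x\in X_m$, the definition of the heights gives
$$y_x^n=r^n\ell_m(x)^ns_m(x)^p\le Cr^n\int_{Q_x}s_m^p,\qquad y_x=r\delta_m\,s_m(x)^{p/n-1}\ge r\delta_m .$$
Therefore
$$\sum_{x\in X_m,\ |z_x-a|<\rho}y_x^{n-\sigma}\le Cr^n(r\delta_m)^{-\sigma}\int_{E_m}s_m^p\le Cr^n(r\mu^2)^{-\sigma}(\gamma\mu^{-2\sigma})^{m-k}\rho^\alpha .$$
By (9), the sum over $m\ge k$ is at most $Cr^n\cdot\frac{4}{c_0r^n}\,\rho^\alpha$. The powers of $r$ cancel, and the lemma follows. ∎

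## 5. Proof of Theorem A

Let $\tau=\log(1+\mu)$. For each pole choose any $\tilde z_x$ with $\beta(\tilde z_x,z_x)\le\tau$; the choice $\tilde z_x=z_x$ is allowed. The standard bound $\beta(z,w)\ge\log(1+|z-w|/y_z)$ gives $|\tilde z_x-z_x|\le\mu y_x$. Put $\tilde\psi_x(t)=(r\ell(x)/|t-\tilde z_x|)^N$. Since $|t-z_x|\ge y_x$,
$$\tilde\psi_x=(1+O(\mu))\psi_x,\qquad|\nabla\tilde\psi_x(t)|\le C\psi_x(t)/|t-z_x|.\tag{11}$$

Define
$$\mathcal A_k=\{f\in C^1(S):\ |f|\le s_k,\ |\nabla f|\le\mu s_k/\ell_k\},\qquad T_kf=f-\sum_{x\in X_k}f(x)\tilde\psi_x .$$

**Lemma 8.** *$T_k\mathcal A_k\subset\theta\mathcal A_{k+1}$.*

*Proof.* We drop the index $k$. Let $f\in\mathcal A_k$ and $g=f/s$. Then $|g|\le1$, and $g$ is Lipschitz with $|\nabla g|\le2\mu/\ell$ a.e. For $t\in S$,
$$Tf(t)=g(t)\big(s(t)-\Psi(t)\big)+\sum_x\big(g(t)-g(x)\big)s(x)\psi_x(t)+\sum_xf(x)\big(\psi_x(t)-\tilde\psi_x(t)\big).$$
By (11), the last sum is $O(\mu\Psi(t))$.

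For the middle sum put $\rho=\ell(t)/\sqrt\mu\le\sqrt\mu$. On $\Delta(t,\rho)$ we have $\ell\ge\ell(t)/2$, so $|g(t)-g(x)|\le C\sqrt\mu$ there. The terms with $x\in\Delta(t,\rho)$ therefore contribute $O(\sqrt\mu\,\Psi(t))$. They include the term of the cell containing $t$. By Lemma 3(a), the remaining terms contribute $O(\delta/\rho)=O(\sqrt\mu\,s(t))$. Since $\mu$ is small in terms of $\eta$,
$$|Tf|\le|s-\Psi|+C\sqrt\mu\,G\le|s-\Psi|+\eta G=\theta s_+ .$$

By (11) and Lemma 3(c),
$$|\nabla Tf|\le\frac{\mu s^2}\delta+\frac{CG^2}{r\delta}\le\frac{Cs_+^2}{r\eta^2\delta}=\frac{C\mu^2}{r\eta^2}\cdot\frac{s_+}{\ell_+}\le\theta\mu\,\frac{s_+}{\ell_+}.\qquad∎$$

*Proof of Theorem A in the ball.* Lemmas 6 and 7 give the geometric assertions. Let $P_z(t)=(1-|z|^2)|t-z|^{-N}$. Given $\zeta$ and $F$, choose $k$ larger than the generation of every point of $F$. Since $s_k$ and $s_k/\ell_k$ are bounded below, $f_k:=P_\zeta$ lies in $A\mathcal A_k$ for some $A>0$.

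Put $f_{m+1}=T_mf_m$ for $m\ge k$. By Lemma 8, $f_m\in A\theta^{m-k}\mathcal A_m$. Since $s_m\le1$, $f_m\to0$ uniformly. By (11) and Lemma 3(b),
$$\sum_{x\in X_m}|f_m(x)|\,\tilde\psi_x\le3A\theta^{m-k}\quad\text{on }S.$$
Telescoping, we obtain real coefficients $\lambda_{m,x}$ with
$$P_\zeta=\sum_{m\ge k}\sum_{x\in X_m}f_m(x)\tilde\psi_x=\sum_{m\ge k}\sum_{x\in X_m}\lambda_{m,x}P_{\tilde z_x},\qquad\sum_{m,x}|\lambda_{m,x}|P_{\tilde z_x}\le\frac{3A}\eta\quad\text{on }S.$$

By Herglotz's theorem, each $u\in\mathcal H$ has the form $u(z)=\int_SP_z\,d\nu$ for a finite signed measure $\nu$. Integrating the series against $\nu$ gives (2), with absolute convergence. The case $u=1$ shows that $\lambda\in\ell^1$.

*The half-space.* Let $\mathcal M:\mathbb B\to\mathbb H$ be a Möbius map. It is a hyperbolic isometry, so $\mathcal M(Z)$ is $R$-separated, and $\|\mathcal M(Z)\|_\alpha\le C$ by Lemma 1. The Kelvin transform $u\mapsto|\mathcal M'|^{(n-1)/2}\,u\circ\mathcal M$ maps $h^+(\mathbb H)$ onto $h^+(\mathbb B)$. Hence (2) transfers to $\mathcal M(Z)$ and its perturbations, with each coefficient multiplied by a positive factor. Absolute convergence for $u=1$ again gives $\lambda\in\ell^1$. ∎

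## 6. Proof of Theorem B

Vertical scalings preserve separation and the Carleson condition, up to constants. So the converse assertion follows from the necessity part of the Carleson–Garnett theorem. We prove the direct assertion. Write $z=(x_z,y_z)$, and let $\omega^w$ be harmonic measure in $\mathbb H$ with pole $w$.

We use Carleson's theorem [C] in the following form. Suppose points $\zeta_j$ of the upper half-plane satisfy $\prod_{i\ne j}|\zeta_j-\zeta_i|/|\zeta_j-\bar\zeta_i|\ge b>0$ for all $j$. Then any data of modulus at most $1$ are interpolated by an analytic function bounded by a constant depending only on $b$.

**Lemma 9.** *For each $q>1$ there is $M=M(q)\ge1$ with the following property. Let $w_j$ be finitely many points of $\mathbb H$ whose heights differ pairwise by a factor of at least $q$, and let $a_j\in[-1,1]$. Then there is a real function $f$ on $\mathbb R^n$ with $\|f\|_\infty\le M$ and $\int f\,d\omega^{w_j}=a_j$ for all $j$.*

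*Proof.* Project $\mathbb H$ to the upper half-plane by $(x,y)\mapsto x_1+iy$, and let $\zeta_j$ be the image of $w_j$. Since
$$\frac{|\zeta_j-\zeta_i|}{|\zeta_j-\bar\zeta_i|}\ge\frac{|y_j-y_i|}{y_j+y_i},$$
Carleson's theorem applies with $b=\prod_{m\ge1}\big(\frac{q^m-1}{q^m+1}\big)^2$. The real part of the interpolating function, composed with the projection, is bounded and harmonic on $\mathbb H$. Let $f$ be its boundary function. ∎

Integrating the hyperbolic metric along a segment shows that
$$|z-z'|\ge R\min(y_z,y_{z'})\qquad(z\ne z'\text{ in }Z).\tag{12}$$
With $K_1=CK$, every cube $I\subset\mathbb R^n$ of side $\rho$ satisfies
$$\sum_{x_z\in I,\ y_z\le\rho}y_z^n\le K_1\rho^n.\tag{13}$$

Let $M=M(1+R/2)$ and fix an integer $L\ge8M$. We will choose $A$ large, then $W\ge A$ large, and then $\varepsilon\le1/W$ small, all in terms of $n,R,K$. Put $w_z=(x_z,\varepsilon y_z)$.

Let $\lambda$ be a finitely supported real function on $Z$. It suffices to find $f$ with
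$$\|f\|_\infty\le M,\qquad\sum_z\lambda_z\int f\,d\omega^{w_z}\ge\tfrac12\|\lambda\|_1 .\tag{14}$$
Indeed, (14) gives $\|\sum\lambda_z\omega^{w_z}\|_{L^1}\ge\|\lambda\|_1/(2M)$. For bounded data $(a_z)$, the functional $\sum\lambda_z\omega^{w_z}\mapsto\sum\lambda_za_z$ then has norm at most $2M\|a\|_\infty$. By Hahn–Banach it is represented by an $L^\infty$ function, whose Poisson integral interpolates the data.

*Blocks.* Consider the bands $W^j\le y<W^{j+1}$, $j\in\mathbb Z$. For some residue class of $j$ modulo $L$, the points in those bands carry at most $\|\lambda\|_1/L$ of the mass of $|\lambda|$. Remove them from the support of $\lambda$, and call what remains $Y$. Then $Y$ splits into *blocks*. The heights in one block lie in an interval $[HW^{-L},H]$, and heights in different blocks differ by a factor of at least $W$.

*Clusters.* Let $U_z\subset\mathbb R^n$ be the ball with centre $x_z$ and radius $A\varepsilon y_z$. Join two points of the same block if their balls meet, and call the connected components *clusters*.

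By (13), at most $J=K_1W^{nL}$ points of a block lie above any cube of side $H$. Joined points satisfy $|x_z-x_{z'}|\le2A\varepsilon H$. If $2A\varepsilon J<\frac12$, it follows that a simple path has at most $J$ vertices. So for small $\varepsilon$, any two points of a cluster satisfy
$$|x_z-x_{z'}|\le2A\varepsilon JH\le\tfrac R2HW^{-L}\le\tfrac R2\min(y_z,y_{z'}).$$
By (12), their heights differ by a factor of at least $1+R/2$. For each cluster $\Gamma$, Lemma 9 now gives $f_\Gamma$ with
$$\|f_\Gamma\|_\infty\le M,\qquad\int f_\Gamma\,d\omega^{w_z}=\operatorname{sgn}\lambda_z\quad(z\in\Gamma).$$

*Disjoint sets.* Let $E_\Gamma$ be $\bigcup_{z\in\Gamma}U_z$ with all the balls of lower blocks removed. The sets $E_\Gamma$ are pairwise disjoint. We claim that
$$\omega^{w_z}(\mathbb R^n\setminus E_\Gamma)\le\frac CA+CK_1\Big(\frac AW\Big)^n\qquad(z\in\Gamma).\tag{15}$$

The first term bounds $\omega^{w_z}(\mathbb R^n\setminus U_z)$. For the second, put $\rho=\varepsilon y_z$, and tile $\mathbb R^n$ by cubes $I_i$ of side $\rho$ centred at $x_z+\rho i$, $i\in\mathbb Z^n$. Consider the points $z'$ of lower blocks with $x_{z'}\in I_i$. They satisfy $y_{z'}\le y_z/W$, so $U_{z'}$ has radius at most $\rho$. The density of $\omega^{w_z}$ on $U_{z'}$ is therefore at most $C\rho^{-n}(1+|i|)^{-N}$. Since $I_i$ lies in a cube of side $y_z/W$, (13) shows that these balls have total measure at most $CK_1(A\rho/W)^n$. Summing over $i$ proves (15).

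*Gluing.* Choose $A$ and then $W$ so that the right side of (15) is at most $1/(16M)$. Put $f=\sum_\Gamma f_\Gamma\mathbf 1_{E_\Gamma}$. Then $\|f\|_\infty\le M$, and for $z\in\Gamma$,
$$\Big|\int f\,d\omega^{w_z}-\operatorname{sgn}\lambda_z\Big|\le2M\,\omega^{w_z}(\mathbb R^n\setminus E_\Gamma)\le\tfrac18 .$$
Hence
$$\sum_z\lambda_z\int f\,d\omega^{w_z}\ge\Big(\frac78\Big(1-\frac1L\Big)-\frac ML\Big)\|\lambda\|_1\ge\frac12\|\lambda\|_1 .$$
This is (14). ∎

## 7. Proof of Corollary C

Let $Z$ be the set given by Theorem A.

1. Suppose $u\in\mathcal H$ vanishes on $Z\setminus F$ with $F$ finite. By (2), $u(\zeta)=0$ for every $\zeta$. So no nonzero finitely supported data can be interpolated, even in $\mathcal H$.

2. Lemma 1 gives (1). Given $\varepsilon>0$, take the value $e^{\varepsilon R}$ at one point of $Z$ and the value $1$ at all others. These data satisfy the compatibility condition of [BN]. If $u\in h^+$ interpolated them, part 1 applied to $u-1$ would give $u\equiv1$, a contradiction.

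3. By [CG], $Z=Z_1\cup\dots\cup Z_m$ with each $Z_i$ interpolating. Let $j$ be least such that $Z_1\cup\dots\cup Z_j$ is not interpolating. Take the two sequences $Z_1\cup\dots\cup Z_{j-1}$ and $Z_j$.

4. Let $t_j=(1+\varepsilon)^{-j}$. The set $Z^{t_0}=Z$ is not interpolating, while $Z^{t_j}$ is interpolating for large $j$ by Theorem B. Take the least $j\ge1$ for which $Z^{t_j}$ is interpolating. Its image is $Z^{t_{j-1}}$, which is not. ∎
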